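\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{ithm}[subsection]{Theorem}
\newtheorem{iprop}[subsection]{Proposition}
\newtheorem{icor}[subsection]{Corollary}
\newtheorem{iquestion}[subsection]{Question}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{para}[equation]{}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
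\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\GL}{GL}

\title[The cohomology of lifts to the Witt vectors]
{The cohomology of lifts to the Witt vectors via homotopy fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $p$-torsion in the cohomology of a variety over $\Q_p$ with good reduction is not determined by the reduction. For every prime $p$ and every $m\ge1$, there are two smooth projective rational varieties over $\Q$, with smooth models over $\Z_{(p)}$ that are isomorphic modulo $p^m$, which have the same Hodge numbers but different mod~$p$ Betti numbers. The proof starts from two congruent actions of a cyclic $p$-group on a projective space. The Sullivan conjecture and root stacks then allow us to detect their fixed loci in the cohomology of smooth projective schemes.
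\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsubsection*{The main theorem}
Let $k$ be a perfect field of characteristic $p$, put $K=W(k)[1/p]$, and let $X$ be a smooth proper $W(k)$-scheme. By smooth and proper base change, the special fibre $X_k$ determines the \'etale cohomology groups $H^j(X_{\overline K},\Z_\ell)$ for $\ell\ne p$. It therefore determines the rank of $H^j(X_{\overline K},\Z_p)$, and only the $p$-torsion remains. The theorem of Fontaine--Messing and Kato \cite{FM87,Kat87} gives
\[
\dim H^j(X_{\overline K},\Fp)=\dim_k H^j_{\mathrm{dR}}(X_k)\qquad\text{for } j\le p-2,
\]
and Bhatt--Morrow--Scholze \cite{BMS18} proved that the left side is at most the right side in every degree. Even when this inequality is strict, one might hope to compute the left side from some finer invariant of $X_k$.

\begin{iquestion}\label{iq}
Let $X_1$ and $X_2$ be smooth projective $W(k)$-schemes with isomorphic special fibres. Are the abelian groups $H^j(X_{1,\overline K},\Z_p)$ and $H^j(X_{2,\overline K},\Z_p)$ isomorphic for all $j$?
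\end{iquestion}

For $p=2$ the answer is no, by \cite[\S2.1]{BMS18}. There a torsor under an elliptic curve is built over an Enriques surface, using the homomorphism $\Z/2\to\mu_2$. This torsor has the same special fibre as the trivial one, but the geometric generic fibres have different $H^1(-,\mathbf F_2)$. A similar construction works over $\Z_p[\zeta_p]$ for any $p$. Over a ramified base, S.~Li \cite{Li20} has also found two lifts with different Hodge numbers.

The torsor construction needs a nontrivial root of unity that is congruent to $1$, and for odd $p$ there is none in $W(k)$. As far as we know, Question~\ref{iq} has been open for every odd prime. We answer it negatively for all $p$, and show that no fixed thickening of the special fibre is enough either.

\begin{ithm}[Theorem~\ref{thm:main}]\label{ithm:main}
Let $p$ be a prime and let $m\ge1$. There are smooth projective $\Z_{(p)}$-schemes $X_1$ and $X_2$, with geometrically connected rational fibres, such that
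\begin{enumerate}
\item $X_1\otimes\Z/p^m\cong X_2\otimes\Z/p^m$,
\item $X_{1,\Q}$ and $X_{2,\Q}$ have the same Hodge numbers, and
\item $\dim H^j(X_1(\C),\Fp)\ne\dim H^j(X_2(\C),\Fp)$ for some $j$.
\end{enumerate}
\end{ithm}

Thus $X_1(\C)$ and $X_2(\C)$ are simply connected manifolds whose integral cohomology groups differ, and differ only in their $p$-torsion. Base change gives a counterexample to Question~\ref{iq} over every $W(k)$. Taking products, we obtain varieties with arbitrarily many lifts whose cohomology groups are pairwise distinct (Corollary~\ref{cor:many}).

Because $m$ is arbitrary, the theorem also gives a converse to smooth and proper base change.

\begin{icor}[Corollary~\ref{cor:converse}]
Let $S$ be a Noetherian $\Z_{(p)}$-scheme. Two geometric points of $S[1/p]$ lie in the same connected component of $S[1/p]$ if and only if every smooth projective $S$-scheme has the same mod~$p$ Betti numbers at these two points.
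\end{icor}

\subsubsection*{Congruent lattices}
We work over the ring $R=\Z_{(p)}\times_{\Z/p^m}\Z_{(p)}$. An $R$-scheme $X$ has two base changes $X_1$, $X_2$ to $\Z_{(p)}$, and these agree modulo $p^m$. In place of a root of unity we use the following.

\begin{iprop}[Proposition~\ref{prop:lattices}]\label{iprop:lattices}
There is a linear action of a cyclic $p$-group $\Gamma$ on a projective space $F$ over $R$ such that $F_1(\C)^\Gamma$ and $F_2(\C)^\Gamma$ have different numbers of connected components.
\end{iprop}

This is an elementary statement about integral representations. The fixed scheme $F^\Gamma$ is of course not smooth over $R$, and the rest of the proof transfers the difference between its two generic fibres to a scheme that is smooth and projective.

\subsubsection*{Homotopy fixed points}
By the Sullivan conjecture, which is a theorem of Carlsson, Lannes and Miller, the $p$-completion of $F_i(\C)^\Gamma$ is a homotopy fixed point space. Such a space is the totalization of a cosimplicial object whose terms are powers of $F_i(\C)$, and whose coface maps are diagonals twisted by elements of $\Gamma$. This cosimplicial object does consist of smooth $R$-schemes. The difference between the fixed loci must appear at some finite stage of the totalization, and we express each finite stage in terms of the complement of a union of twisted diagonals. The link between cosimplicial mapping spaces and complements of diagonals goes back to Bendersky--Gitler \cite{BG91}.

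In our situation the intersection of all the twisted diagonals is the singular scheme $F^\Gamma$. We make it empty by multiplying the diagonals by linear subspaces of an auxiliary projective space. This leads to the following.

\begin{iprop}[Proposition~\ref{prop:arrangement}]\label{iprop:arr}
There are a product $Y$ of projective spaces over $R$, and finitely many closed subschemes of $Y$ all of whose intersections are smooth over $R$, such that the complement $U$ of their union has different mod~$p$ Betti numbers on its two complex fibres.
\end{iprop}

\subsubsection*{Root stacks}
It remains to make $U$ proper. We compactify it by a normal crossings divisor, and extract a $p$th root of each component. Infinite root stacks are known to have the profinite homotopy type of the open part \cite{CSST17}. For mod~$p$ Betti numbers one root is enough: those of $U$ are given by an alternating sum over the strata of the root stack (Proposition~\ref{prop:root}). Hence one of these strata has different Betti numbers on its two fibres. It is a smooth proper Artin stack over $R$, and we approximate it by a smooth projective scheme using the method of Godeaux--Serre \cite{Ser58}, as is done for classifying stacks in \cite{BMS18,ABM21}.

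\subsubsection*{What is not proved}
The finite stage above is found by a limit argument, so we obtain no explicit bound for the degree $j$ or for the dimension in Theorem~\ref{ithm:main}. In particular we do not determine the first degree in which Question~\ref{iq} fails. For odd $p$, we also do not know whether two lifts to $W(k)$ can have different geometric \'etale fundamental groups.

\subsection{A guide to the paper}
Section~\ref{sec:lattices} fixes notation and proves Proposition~\ref{iprop:lattices}. Section~\ref{sec:fixed} states the results we use from homotopy theory, and deduces Proposition~\ref{iprop:arr}. Section~\ref{sec:root} passes from open varieties to projective ones. The main theorem and its corollaries are proved in Section~\ref{sec:main}.

\section{Congruent lattices}\label{sec:lattices}
From now on we fix a prime $p$ and an integer $m\ge1$. In this section we construct two integral representations of a cyclic $p$-group which agree modulo $p^m$ and involve different numbers of characters.

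\subsection{Notation}
\begin{para}
Put $\cO=\Z_{(p)}$ and
\[
R=\{(a,b)\in\cO\times\cO : a\equiv b \bmod p^m\}\cong\cO[x]/(x^2-p^mx),
\]
where $x=(0,p^m)$. This is a Noetherian local ring with residue field $\Fp$. If $X$ is a scheme or an algebraic stack over $R$, we write $X_1$ and $X_2$ for its base changes along the two projections $R\to\cO$. They are canonically isomorphic modulo $p^m$.

The cohomology $H^*(X_i)$ always means the singular cohomology of the complex points, and $C^*$ denotes singular cochains. The coefficients are $\Fp$ unless we say otherwise. Our stacks are quotients of schemes by tori, so that their cohomology is equivariant cohomology. For a space, stack or complex $Z$ we put
\[
P(Z)=\sum_j\dim H^j(Z)\,z^j .
\]
\end{para}

\begin{defn}
A scheme or stack $X$ of finite type over $R$ is \emph{balanced} if $P(X_1)=P(X_2)$, and \emph{unbalanced} otherwise. A smooth projective $R$-scheme is \emph{of Tate type} if the Hodge numbers $h^{a,b}$ of both complex fibres vanish for $a\ne b$. We allow the empty scheme.
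\end{defn}

\subsection{Extensions of cyclic modules}
\begin{para}
Let $B$ be a commutative ring, and write $[h]=B[t]/(h)$ for $h\in B[t]$. Given monic polynomials $f,g,h\in B[t]$, let $M(f,g;h)$ be the $B[t]$-module with generators $e,e'$ and relations
\[
fe=he',\qquad ge'=0 .
\]
Its formation commutes with base change in $B$. As $f$ is not a zero divisor, there is an exact sequence
\[
0\to[g]\to M(f,g;h)\to[f]\to0 .
\]
So $M(f,g;h)$ is finite free over $B$, it is killed by $fg$, and $t$ acts on it with characteristic polynomial $fg$. Extensions of this kind are standard in the integral representation theory of cyclic groups; see \cite{HR62}.
\end{para}

\begin{lem}\label{lem:split}
If $h$ divides both $f$ and $g$, then $M(f,g;h)\cong[h]\oplus[fg/h]$.
\end{lem}

\begin{proof}
Write $f=hf_0$, and use the generators $e$ and $e''=e'-f_0e$. The relations become $he''=0$ and $ge''+gf_0e=0$. Since $h$ divides $g$, they are equivalent to $he''=0$ and $gf_0e=0$.
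\end{proof}

\subsection{Two actions on a projective space}

\begin{prop}\label{prop:lattices}
There is a linear action of a cyclic $p$-group $\Gamma$ on a projective space $F$ over $R$ such that $F_2(\C)^\Gamma$ has $p-1$ more connected components than $F_1(\C)^\Gamma$.
\end{prop}

\begin{proof}
We use a bar for reduction modulo $p^m$, and write $\Phi_n$ for the $n$th cyclotomic polynomial. Put
\[
(\phi_1,n_1)=(t-1,\ (p-1)p^{m-1}),\qquad(\phi_2,n_2)=(\Phi_p,\ p^{m-1}).
\]
Since $\Phi_p\equiv(t-1)^{p-1}\bmod p$, the polynomials $\phi_1^{n_1}$ and $\phi_2^{n_2}$ have the same image $H$ in $\overline\cO[t]$. The finite ring $\overline\cO[t]/(H)$ is local with maximal ideal $(p,t-1)$, and this ideal contains $\Phi_{p^a}$ for all $a\ge1$. Choose $s\ge1$ such that its $s$th power is zero, and set
\[
f=\prod_{a=2}^{s+1}\Phi_{p^a},\qquad g=\prod_{a=s+2}^{2s+1}\Phi_{p^a}.
\]
Then $H$ divides $\bar f$ and $\bar g$.

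Let $\Gamma$ be the cyclic group of order $p^{2s+1}$ with generator $t$. For $i=1,2$ define $\cO[t]$-modules
\[
L_i=\bigoplus_{j=0}^{n_i-1}M(\phi_if,g;\phi_i^{j+1}),\qquad
N_i=\bigoplus_{j=0}^{n_i-1}M(f,g;\phi_i^{j}).
\]
They are killed by $\phi_ifg$, which divides $t^{|\Gamma|}-1$, so they are representations of $\Gamma$ on finite free $\cO$-modules. Modulo $p^m$, Lemma~\ref{lem:split} applies to every summand, and gives
\[
\overline L_i\cong\bigoplus_{j=0}^{n_i-1}\bigl([\bar\phi_i^{\,j+1}]\oplus[\bar f\bar g/\bar\phi_i^{\,j}]\bigr),\qquad
\overline N_i\cong\bigoplus_{j=0}^{n_i-1}\bigl([\bar\phi_i^{\,j}]\oplus[\bar f\bar g/\bar\phi_i^{\,j}]\bigr).
\]
As $[1]=0$, it follows that $\overline L_i\cong\overline N_i\oplus[H]$. Hence the representations
\[
V_1=\cO\oplus L_1\oplus N_2,\qquad V_2=\cO\oplus N_1\oplus L_2,
\]
in which $\Gamma$ acts trivially on $\cO$, are isomorphic modulo $p^m$. Choose bases of $V_1$ and $V_2$ whose reductions correspond under such an isomorphism. The two actions then define a homomorphism $\Gamma\to\GL_n(R)$, and so an action on $F=\PP^{n-1}_R$.

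The components of $F_i(\C)^\Gamma$ are the projectivized eigenspaces of $t$ on $V_i\otimes\C$. The eigenvalues are the roots of $(t-1)fg$ if $i=1$, and the roots of $(t-1)\Phi_pfg$ if $i=2$. The result follows.
\end{proof}

\begin{rem}
The group has to depend on $m$. Indeed, by Maranda's theorem \cite{Mar53}, a $\Z_p[\Gamma]$-lattice is determined by its reduction modulo $p|\Gamma|$.
\end{rem}

\section{Fixed points and arrangements of diagonals}\label{sec:fixed}
We now turn Proposition~\ref{prop:lattices} into an unbalanced smooth quasi-projective $R$-scheme. We first describe the cohomology of a fixed locus as a colimit, and then realize the terms of this colimit geometrically.

\subsection{The Sullivan conjecture}
\begin{para}\label{para:cobar}
Let $F$ be a space, or a separated scheme, with an action of a finite group $\Gamma$. For a finite set $I$, let $\Gamma$ act on $\Gamma^I$ by left multiplication in every coordinate, and put
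\[
F^{(I)}=\Map_\Gamma(\Gamma^I,F).
\]
This is covariant in $I$. We have $F^{(\emptyset)}=F^\Gamma$. If $I\ne\emptyset$ then $\Gamma$ acts freely on $\Gamma^I$, so $F^{(I)}$ is a product of $|\Gamma|^{|I|-1}$ copies of $F$.

Write $[n]=\{0,\dots,n\}$, with $[-1]=\emptyset$. For $I\subseteq[n]$, the map $F^{(I)}\to F^{([n])}$ is the closed embedding of those functions that depend only on the coordinates in $I$. It follows, in the case of schemes by looking at functors of points, that
\begin{equation}\label{eq:intersect}
F^{(I)}\cap F^{(J)}=F^{(I\cap J)}.
\end{equation}

When $F$ is a space, the cosimplicial space $n\mapsto F^{([n])}$ is $\Map_\Gamma(E\Gamma_\bullet,F)$, whose totalization is the homotopy fixed point space $F^{h\Gamma}$. For $n\ge-1$ we define $A_n(F)$ to be the total complex of
\[
C^*(F^{([n])})\to\cdots\to\bigoplus_{|I|=2}C^*(F^{(I)})\to\bigoplus_{|I|=1}C^*(F^{(I)}).
\]
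Here $I$ runs through the nonempty subsets of $[n]$, the arrows are alternating sums of restriction maps, and $C^q(F^{(I)})$ is placed in degree $q-|I|+1$. Thus $A_{-1}(F)=0$, the complex $A_n(F)$ is zero in degrees less than $-n$, and $A_l(F)$ is a subcomplex of $A_n(F)$ for $l\le n$.
\end{para}

We need two theorems from homotopy theory. We write $Z^\wedge_p$ for the Bousfield--Kan $\Fp$-completion of a space $Z$. Recall that $Z$ is \emph{$p$-complete} if $Z\to Z^\wedge_p$ is a weak equivalence, and \emph{$p$-good} if this map is an isomorphism on mod~$p$ homology. A space with simply connected components is $p$-good, and the completion of a $p$-good space is $p$-complete \cite{BK72}.

The first theorem is the Sullivan conjecture; see \cite{Car91,DMN89,Lan92}.

\begin{thm}[Carlsson, Lannes, Miller]\label{thm:sullivan}
If $\Gamma$ is a finite $p$-group and $F$ is a finite $\Gamma$-CW complex, then the natural map $(F^\Gamma)^\wedge_p\to(F^\wedge_p)^{h\Gamma}$ is a weak equivalence.
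\end{thm}

The second is a case of \cite[Thm.~6.1]{Shi96}. Its conclusion is the strong convergence of the homology spectral sequence of \cite{Bou87}.

\begin{thm}[Shipley]\label{thm:shipley}
Let $Z^\bullet$ be a fibrant cosimplicial space. Suppose that each $Z^n$ is $p$-complete, that $\Tot Z^\bullet$ is $p$-good, and that the mod~$p$ homology of each of these spaces is finite-dimensional in every degree. Then for all $j$ the map
\[
H_j(\Tot Z^\bullet)\to\{H_j(\Tot_nC_*(Z^\bullet))\}_n,
\]
from the constant tower, is an isomorphism of pro-groups.
\end{thm}

\begin{cor}\label{cor:colimit}
Let a finite $p$-group $\Gamma$ act linearly on a complex projective space $F$. Then for all $j$ we have
\[
\varinjlim_nH^j(A_n(F))\cong H^j(F^\Gamma).
\]
\end{cor}

\begin{proof}
Consider the fibrant cosimplicial space $Z^\bullet=\Map_\Gamma(E\Gamma_\bullet,F^\wedge_p)$. Since $F$ is simply connected, each $Z^n$ is $p$-complete, and $F^{([n])}\to Z^n$ is an isomorphism on mod~$p$ homology. By Theorem~\ref{thm:sullivan} we have $\Tot Z^\bullet\simeq(F^\Gamma)^\wedge_p$. As $F^\Gamma$ is a finite disjoint union of projective spaces, this space is $p$-good, with homology $H_*(F^\Gamma)$. So Theorem~\ref{thm:shipley} gives a pro-isomorphism
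\[
H_j(F^\Gamma)\to\{H_j(\Tot_nC_*(F^{([\bullet])}))\}_n .
\]
The $n$th partial totalization of a cosimplicial complex is the homotopy limit of its restriction to the poset of nonempty subsets of $[n]$, compatibly with the transition maps \cite[Lem.~1.2.4.17]{Lur17}. The linear dual of $\Tot_nC_*(F^{([\bullet])})$ is therefore quasi-isomorphic to $A_n(F)$, and we conclude by dualizing.
\end{proof}

\begin{cor}\label{cor:stage}
Let $\Gamma$ and $F$ be as in Proposition~\ref{prop:lattices}. There are integers $-1\le l<n$ for which the two complexes
\[
K_i=A_n(F_i(\C))/A_l(F_i(\C))\qquad(i=1,2)
\]
satisfy $P(K_1)\ne P(K_2)$.
\end{cor}

\begin{proof}
Suppose not, and abbreviate $A_n=A_n(F_i(\C))$. Taking $l=-1$ shows that the numbers $\dim H^j(A_n)$, which are finite, do not depend on $i$. Let $r^j_{l,n}$ be the rank of $H^j(A_l)\to H^j(A_n)$. The long exact sequence gives
\[
r^j_{l,n}+r^{j+1}_{l,n}=\dim H^j(A_n)+\dim H^{j+1}(A_l)-\dim H^j(A_n/A_l).
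\]
Since $r^j_{l,n}=0$ for $j<-n$, induction on $j$ shows that these ranks do not depend on $i$. Neither, then, does
\[
\dim\varinjlim_nH^0(A_n)=\sup_l\,\inf_{n>l}\,r^0_{l,n}.
\]
By Corollary~\ref{cor:colimit} this is the number of components of $F_i(\C)^\Gamma$, which contradicts Proposition~\ref{prop:lattices}.
\end{proof}

\subsection{Arrangements}

\begin{defn}
An \emph{arrangement} is a smooth projective $R$-scheme $Y$ of pure relative dimension, together with finitely many closed subschemes $Y_a$ such that every scheme-theoretic intersection $Y_S=\bigcap_{a\in S}Y_a$ is smooth over $R$. Its \emph{complement} is $Y\setminus\bigcup_aY_a$. It is \emph{of Tate type} if all the $Y_S$ are, including $Y_\emptyset=Y$.
\end{defn}

\begin{prop}\label{prop:arrangement}
There is an arrangement whose complement is unbalanced, and in which every nonempty $Y_S$ is a product of projective spaces over $R$. In particular it is of Tate type.
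\end{prop}

\begin{proof}
Take $F$, $l$ and $n$ as in Corollary~\ref{cor:stage}, and let $M\ge1$. Let $\PP$ be the projective space over $R$ whose homogeneous coordinates come in blocks of size $M$, indexed by $a=l+1,\dots,n$. For $a>l$ let $\PP_a\subset\PP$ be the locus where the $a$th block vanishes, and for $0\le a\le l$ put $\PP_a=\PP$. Define
\[
Y=F^{([n])}\times_R\PP,\qquad Y_a=F^{([n]\setminus\{a\})}\times_R\PP_a\qquad(a\in[n]).
\]
Let $S\subseteq[n]$ have complement $I$, and put $\PP_S=\bigcap_{a\in S}\PP_a$. By \eqref{eq:intersect} we have
\[
Y_S=F^{(I)}\times_R\PP_S .
\]
If $I\subseteq[l]$, and in particular if $I=\emptyset$, then $\PP_S$ is empty. Otherwise $F^{(I)}$ is a power of $F$, and $\PP_S$ is a linear subspace of dimension at least $M-1$. So we have an arrangement of the required form. Let $U$ be its complement.

We now pass to the $i$th complex fibre. By the Mayer--Vietoris resolution for closed subspaces, $H^*_c(U_i)$ is the cohomology of the total complex of
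\begin{equation}\label{eq:MV}
C^*(Y_i)\to\bigoplus_{|S|=1}C^*(Y_{S,i})\to\bigoplus_{|S|=2}C^*(Y_{S,i})\to\cdots .
\end{equation}
The nonzero terms are indexed by the subsets $I\not\subseteq[l]$, and the term for $I$ lies in column $n+1-|I|$. The same is true of $K_i[-n]$. Up to the usual choices of signs, the cross product and the restrictions from $\PP$ to $\PP_S$ therefore define a map from $K_i[-n]\otimes C^*(\PP(\C))$ to the total complex of \eqref{eq:MV}.

On the cohomology of each term, this map is surjective with kernel in degrees at least $2M$. So it is an isomorphism on total cohomology in degrees at most $2M-2$, and
\[
\sum_j\dim H^j_c(U_i)\,z^j\equiv\frac{z^nP(K_i)}{1-z^2}\pmod{z^{2M-1}} .
\]
The polynomials $z^nP(K_1)$ and $z^nP(K_2)$ are distinct, and they do not depend on $M$. Hence for large $M$ the left side depends on $i$. Finally, $U_1(\C)$ and $U_2(\C)$ are complex manifolds of the same pure dimension, so Poincar\'e duality shows that $U$ is unbalanced.
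\end{proof}

\begin{rem}
The group $\Gamma$ acts trivially on the cohomology of $F_i$. So the spectral sequences of \eqref{eq:MV} for $i=1,2$ have the same first differential, and the same second page. It is their higher differentials that distinguish the two fibres.
\end{rem}

\section{Root stacks and projective approximation}\label{sec:root}
The aim of this section is Corollary~\ref{cor:projective}, which produces an unbalanced smooth projective scheme from an arrangement with unbalanced complement.

\subsection{Normal crossings compactifications}
\begin{para}
A \emph{normal crossings divisor} on a smooth $R$-scheme $Y$ will mean a finite list $D=(D_1,\dots,D_r)$ of effective Cartier divisors such that each $D_S=\bigcap_{a\in S}D_a$ is either empty, or smooth over $R$ of codimension $|S|$ in $Y$. We put $D_\emptyset=Y$. The next lemma is the usual wonderful blow-up \cite{MP98,Li09}. We include the argument because our base is not a field.
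\end{para}

\begin{lem}\label{lem:snc}
Let $U$ be the complement of an arrangement of Tate type. Then $U$ is the complement of a normal crossings divisor $D$ in a smooth projective $R$-scheme of pure relative dimension, with all the $D_S$ of Tate type.
\end{lem}

\begin{proof}
We consider triples $(Y,D,\cZ)$, where $Y$ is smooth and projective of pure relative dimension, $D$ is a normal crossings divisor on $Y$, and $\cZ$ is a finite set of nonempty closed subschemes of $Y$, smooth over $R$. We require the following.
\begin{enumerate}
\item The intersection of two members of $\cZ$ is empty or lies in $\cZ$.
\item $D$ restricts to a normal crossings divisor on each member of $\cZ$.
\item $Z\cap D_S$ is of Tate type for all $S$ and all $Z\in\cZ\cup\{Y\}$.
\item $U$ is the complement of $D$ and of the members of $\cZ$.
\end{enumerate}
The given arrangement provides such a triple with $D$ empty. It is enough to show that if $\cZ\ne\emptyset$ then we can decrease $|\cZ|$.

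Let $C$ be a minimal member of $\cZ$. By (1), every member either contains $C$ or is disjoint from it. Blow up $Y$ along $C$, and add the exceptional divisor to the pullback of $D$. Replace the members of $\cZ$ by their strict transforms, discarding the empty ones, among which is that of $C$. Condition (4) is clearly preserved.

To check (1) and (2), let $Z,Z'\in\cZ$ contain $C$, and work near a point of $C$. Choose a tuple $v$ of functions vanishing on $Z$ which restricts to a minimal system of equations for $Z\cap Z'$ in $Z'$. Choose a tuple $w$ in the same way, with $Z$ and $Z'$ exchanged. Complete $v$ to a minimal system of equations $(u,v)$ for $Z$. After subtracting combinations of $v$, we may assume that $u$ vanishes on $Z'$. Then $(u,v,w)$ is a minimal system of equations for $Z\cap Z'$, and by counting dimensions $(u,w)$ is one for $Z'$. Extend $(u,v,w)$ to a minimal system of equations for $C$. By (2), this system and the equations of the $D_a$ through our point form part of a system of \'etale coordinates over $R$. So we may suppose that $C$, $Z$, $Z'$ and the $D_a$ are coordinate subspaces of an affine space, the coordinates defining the $D_a$ being different from those defining $C$. In that case (1) and (2) are immediate on the standard charts of the blow-up.

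Finally, each new scheme $Z\cap D_S$ is an old one, or the blow-up of an old one along its intersection with $C$, or a disjoint union of projective bundles over components of such an intersection. So (3) is preserved.
\end{proof}

\subsection{The cohomology of root stacks}
\begin{para}\label{para:root}
Let $Y$ be a smooth projective $R$-scheme of pure relative dimension, and let $D=(D_1,\dots,D_r)$ be a normal crossings divisor on $Y$ with complement $U$. The $D_a$ define a smooth morphism $Y\to[\mathbf A^1/\mathbf G_m]^r$. Let $\cY\to Y$ be the pullback of the $p$th power map of $[\mathbf A^1/\mathbf G_m]^r$; this is the stack of $p$th roots of the $D_a$ \cite{Cad07}. It carries line bundles $\mathcal L_a$ with sections whose $p$th powers define the $D_a$.

Let $\cD_S\subseteq\cY$ be the locus where the sections indexed by $S$ vanish. Since $\cY$ is again smooth over $[\mathbf A^1/\mathbf G_m]^r$, each $\cD_S$ is smooth over $R$, of the same relative dimension as $D_S$. Zariski locally on $D_S$, it is the quotient of a finite flat $D_S$-scheme by $\mu_p^r$. Its coarse space is $D_S$, and its complex fibres are Deligne--Mumford stacks.
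\end{para}

\begin{lem}\label{lem:oneroot}
Let $\cW$ be a smooth Deligne--Mumford stack of finite type over $\C$, and let $E\subset\cW$ be a smooth divisor. Let $\pi:\cW'\to\cW$ be the stack of $p$th roots of $E$, and let $E'\subset\cW'$ be the reduced preimage of $E$. Then
\[
P(\cW\setminus E)=P(\cW')-z^2P(E').
\]
\end{lem}

\begin{proof}
Let $\jmath$ be the inclusion of $\cW\setminus E=\cW'\setminus E'$ in $\cW$. Restriction gives a map $R\pi_*\Fp\to R\jmath_*\Fp$, which is an isomorphism away from $E$. Its stalk at a point of $E$ is the map on group cohomology
\[
H^*(\Z/p,\Fp)\to H^*(\Z,\Fp)
\]
induced by a surjection $\Z\to\Z/p$. This is bijective in degrees $0$ and $1$, and its target vanishes in higher degrees. So the composite
\[
\tau_{\le1}R\pi_*\Fp\to R\pi_*\Fp\to R\jmath_*\Fp
\]
is an isomorphism, and $H^*(\cW')\to H^*(\cW\setminus E)$ is surjective. The Gysin sequence of $E'\subset\cW'$ therefore breaks up into short exact sequences
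\[
0\to H^{j-2}(E')\to H^j(\cW')\to H^j(\cW\setminus E)\to0 .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:root}
In the situation of \ref{para:root}, for $i=1,2$ we have
\[
P(U_i)=\sum_{S\subseteq\{1,\dots,r\}}(-z^2)^{|S|}P(\cD_{S,i}).
\]
In particular, if $U$ is unbalanced then so is some $\cD_S$.
\end{prop}

\begin{proof}
For $0\le a\le r$ and $S\subseteq\{a+1,\dots,r\}$, let $\cW_{S,a}$ be the $i$th complex fibre of $\cD_S\setminus\bigcup_{b\le a}\cD_{\{b\}}$. If $a\ge1$, then $\cW_{S,a-1}$ is obtained from a smooth stack by extracting a $p$th root of the pullback of $D_a$, which is a smooth divisor. The reduced preimage of this divisor is $\cW_{S\cup\{a\},a-1}$, and its complement is $\cW_{S,a}$. By Lemma~\ref{lem:oneroot},
\[
P(\cW_{S,a})=P(\cW_{S,a-1})-z^2P(\cW_{S\cup\{a\},a-1}).
\]
Now start from $\cW_{\emptyset,r}=U_{i,\C}$, and apply this for $a=r,\dots,1$.
\end{proof}

\subsection{Approximation by projective schemes}
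\begin{para}
We use two further standard results. The first is Poonen's Bertini theorem \cite[Thm.~1.2]{Poo04}: given a smooth locally closed subscheme of a projective space over $\Fp$, and finitely many closed points of that projective space, there is a hypersurface which avoids the points and meets the subscheme transversally. The second is Artin's vanishing theorem \cite[\S4.1]{BBD82}: if $\mathcal K\in{}^pD^{\ge0}$ is a constructible complex with field coefficients on an affine complex variety $Z$, then $H^q_c(Z,\mathcal K)=0$ for $q<0$.
\end{para}

\begin{prop}\label{prop:approx}
In the situation of \ref{para:root}, suppose that $\cD_S$ is nonempty, and let $c\ge1$. There are a smooth projective $R$-scheme $T$ of pure relative dimension $c$, a morphism $T\to\cD_S$, and a line bundle on $T$, with first Chern class $\eta$, such that pullback and multiplication by $\eta^a$ give isomorphisms
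\[
\bigoplus_{a\ge0}H^{j-2a}(\cD_{S,i},\Lambda)\xrightarrow{\ \sim\ }H^j(T_i,\Lambda)
\]
for $i=1,2$, for $j<c$, and for $\Lambda=\Fp$ or $\Q$.
\end{prop}

\begin{proof}
Let $\mathcal L_0$ be the trivial line bundle, put $\cE=\bigoplus_{a=0}^r\mathcal L_a^{\oplus(c+1)}$, and let $\cP\to\cD_S$ be the bundle of lines in $\cE$. It is smooth over $R$, of some pure relative dimension $d\ge c$. Let $\cP^\circ\subseteq\cP$ be the open locus of lines with nonzero projection to each of the $r+1$ summands. Its complement has codimension at least $c+1$ in every fibre. The stabilizer of a point of $\cD_S$ is a subgroup scheme of $\mu_p^r$, which acts trivially on $\mathcal L_0$, and through the $a$th projection on $\mathcal L_a$ for $a\ge1$. So $\cP^\circ$ has trivial stabilizers.

Write $\pi:\cD_S\to D_S$ for the projection. The coarse space of $\cP$ is
\[
Q=\Proj_{D_S}(\pi_*\Sym\cE^\vee).
\]
Locally on $D_S$ this is the quotient of a projective scheme by $\mu_p^r$, and the graded algebra is finitely generated. So $Q$ is projective over $R$. The map $\cP\to Q$ identifies $\cP^\circ$ with an open subscheme $Q^\circ$, smooth over $R$, and the special fibre of $Q\setminus Q^\circ$ has dimension at most $d-c-1$.

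Embed $Q$ in a projective space over $R$, and apply Poonen's theorem $d-c$ times to the special fibre. At each step we require the hypersurface to be transverse to what remains of $Q^\circ_{\Fp}$, and to avoid one closed point on each irreducible component of what remains of $(Q\setminus Q^\circ)_{\Fp}$. Lift the $d-c$ equations to $R$, and let $T\subseteq Q$ be their zero scheme. The special fibre of $T$ lies in $Q^\circ$, and by the Jacobian criterion $T$ is smooth of relative dimension $c$ along it. As $T$ is proper over the local ring $R$, it follows that $T\subseteq Q^\circ$ and that $T$ is smooth of pure relative dimension $c$. The morphism and the line bundle in the statement are restricted from $\cP$.

We now work on the $i$th complex fibre. Let $\jmath:Q_i^\circ\to Q_i$ be the inclusion. Then $\mathcal K=R\jmath_*\Lambda[d]$ lies in ${}^pD^{\ge0}$, since $Q_i^\circ$ is smooth of dimension $d$ and $R\jmath_*$ is left $t$-exact. The variety $Q_i\setminus T_i$ is a union of $d-c$ affine open subsets. By Artin's theorem and Mayer--Vietoris,
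\[
H^q_c(Q_i\setminus T_i,\mathcal K)=0\qquad\text{for }q\le c-d .
\]
So $H^q(Q_i,\mathcal K)\to H^q(T_i,\mathcal K)$ is bijective for $q<c-d$. Because $T_i\subseteq Q_i^\circ$, this says that
\[
H^j(\cP_i^\circ,\Lambda)\to H^j(T_i,\Lambda)
\]
is bijective for $j<c$. In these degrees $H^j(\cP_i,\Lambda)=H^j(\cP_i^\circ,\Lambda)$ by the bound on the codimension. The projective bundle formula completes the proof.
\end{proof}

\begin{cor}\label{cor:projective}
Suppose that some arrangement of Tate type has unbalanced complement. Then there is an unbalanced smooth projective $R$-scheme $T$, of pure relative dimension, whose two complex fibres have the same Hodge numbers.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:snc} and Proposition~\ref{prop:root} there is an unbalanced stack $\cD_S$ as in \ref{para:root}, with $D_S$ of Tate type. The scheme $T$ of Proposition~\ref{prop:approx} satisfies
\[
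P(T_i)\equiv\frac{P(\cD_{S,i})}{1-z^2}\pmod{z^c},
\]
so it is unbalanced once $c$ is large.

It remains to compare Hodge numbers. We have $H^*(\cD_{S,i},\Q)=H^*(D_{S,i},\Q)$. So for $j<c$, the group $H^j(T_i,\Q)$ is spanned by products of powers of $\eta$ with classes pulled back from $D_{S,i}$. Together with Poincar\'e duality, this shows that $h^{a,b}(T_i)=0$ unless $a=b$ or $a+b=c$. For $2a\ne c$ the number $h^{a,a}(T_i)$ is thus a rational Betti number. It is independent of $i$ by smooth and proper base change with $\Q_\ell$-coefficients, for a prime $\ell\ne p$. The Euler characteristics $\chi(T_{i,\C},\Omega^a)$ are independent of $i$ by flatness, and they determine the remaining numbers $h^{a,c-a}(T_i)$.
\end{proof}

\section{Lifts with different cohomology}\label{sec:main}
We can now prove the results stated in the introduction.

\subsection{The main theorem}

\begin{thm}\label{thm:main}
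There is an unbalanced smooth projective $R$-scheme $X$, with geometrically connected rational fibres, whose two complex fibres have the same Hodge numbers. The $\Z_{(p)}$-schemes $X_1$ and $X_2$ then have all the properties listed in Theorem~\ref{ithm:main}.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:arrangement} there is a scheme $T$ as in Corollary~\ref{cor:projective}, say of relative dimension $c$. Embed it in $\PP^N_R$ with $N\ge c+2$, and let $X$ be the blow-up of $\PP^N_R$ along $T$. Since $T$ is smooth over $R$, the scheme $X$ is smooth and projective over $R$, and its formation commutes with base change. In particular its fibres are geometrically connected and rational. The blow-up formula gives
\[
P(X_1)-P(X_2)=(z^2+z^4+\dots+z^{2(N-c-1)})\bigl(P(T_1)-P(T_2)\bigr)\ne0 .
\]
The same formula for Hodge numbers shows that those of the two complex fibres agree. Finally, $X_1$ and $X_2$ are isomorphic modulo $p^m$, because the two maps $R\to\cO\to\Z/p^m$ are equal.
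\end{proof}

\begin{cor}\label{cor:many}
For every $n\ge1$ there is a smooth projective $\Z/p^m$-scheme, with rational special fibre, which has $n+1$ smooth projective lifts to $\Z_{(p)}$ whose complex fibres have pairwise non-isomorphic graded integral cohomology groups.
\end{cor}

\begin{proof}
Take $X_1^a\times X_2^{n-a}$ for $0\le a\le n$. The power series $P(X_1)/P(X_2)$ has constant term $1$ and is not equal to $1$, so it has infinite order. Hence the polynomials $P(X_1)^aP(X_2)^{n-a}$ are distinct, and we conclude by the universal coefficient theorem.
\end{proof}

\subsection{A converse to smooth and proper base change}
In the last statement we allow $m$ to vary.

\begin{cor}\label{cor:converse}
Let $S$ be a Noetherian $\Z_{(p)}$-scheme, and let $s$ and $s'$ be geometric points of $S[1/p]$. The following are equivalent.
\begin{enumerate}
\item The points $s$ and $s'$ lie in the same connected component of $S[1/p]$.
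\item For every smooth projective $S$-scheme $Z$ and every $j$, we have
\[
\dim H^j_{\text{\rm\'et}}(Z_s,\Fp)=\dim H^j_{\text{\rm\'et}}(Z_{s'},\Fp).
\]
\end{enumerate}
\end{cor}

\begin{proof}
Smooth and proper base change over $S[1/p]$ shows that (1) implies (2).

If (1) fails, there is an idempotent $e\in H^0(S,\cO_S)[1/p]$ with $e(s)=0$ and $e(s')=1$. Write $e=y/p^m$ with $y\in H^0(S,\cO_S)$ and $m\ge1$. After multiplying numerator and denominator by a power of $p$, we may assume that $y^2=p^my$. For this value of $m$, sending $x$ to $y$ defines a morphism $S\to\Spec R$, which takes $s$ and $s'$ to the two generic points. Let $Z$ be the pullback of the scheme $X$ of Theorem~\ref{thm:main}. \'Etale cohomology is unchanged by extensions of algebraically closed fields, and over $\C$ it agrees with singular cohomology. So the mod~$p$ Poincar\'e polynomials of $Z_s$ and $Z_{s'}$ are $P(X_1)$ and $P(X_2)$, and (2) fails.
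\end{proof}

\end{document}
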